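\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem*{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Pro}{Proposition}
\theoremstyle{remark}
\newtheorem*{Ex}{Example}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\SU}{\mathit{SU}}

\begin{document}
\title[Weak amenability of $A_p(G)$]
{Weak amenability of Fig\`a-Talamanca--Herz algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

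\section{Introduction and Main results}\label{intro}

A commutative Banach algebra $A$ is \emph{weakly amenable} when zero is the
only bounded derivation $D:A\to A'$. We identify $D$ with the form
$\Psi(u,v)=\langle Du,v\rangle$. Thus a \emph{derivation on $A$} will mean a
bounded bilinear form satisfying
\[
\Psi(u_1u_2,v)=\Psi(u_1,u_2v)+\Psi(u_2,u_1v).
\]
It is \emph{cyclic} if it is antisymmetric, and $A$ is \emph{cyclically
amenable} when zero is the only cyclic derivation.

Losert \cite{Lo} proved that the Fourier algebra $A(G)$ of a non-abelian
connected locally compact group is never weakly amenable. This algebra is the
member $p=2$ of the scale of Fig\`a-Talamanca--Herz algebras $A_p(G)$,
$1<p<\infty$. We decide weak amenability for every $p$ and every $G$. The answer
depends on $p$, and Losert's theorem turns out to be an endpoint case.

For a real Lie algebra $\fg$ with basis $X_1,\dots,X_n$ and $r\ge0$ put
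\begin{gather*}
P(\omega)=\det\bigl(\delta_{ij}+\omega([X_i,X_j])\bigr)\qquad(\omega\in\fg^*),\\
\fg_r=\Bigl\{X\in\fg:\ \sup_{\omega}\frac{|\omega(X)|^r}{P(\omega)}<\infty\Bigr\},
\qquad \kappa(\fg)=\max\{r:\fg_r\ne0\},
\end{gather*}
with $\kappa(0)=0$. We shall see that $\fg_r$ is an ideal, independent of the
basis, and that the maximum exists. A connected Lie group $H$ is
\emph{immersed} in a locally compact group $G$ if there is a continuous
homomorphism $H\to G$ with discrete kernel. Writing $\fh$ for the Lie algebra of
$H$, let
\[
\kappa(G)=\sup\{\kappa(\fh): H\text{ immersed in }G\}\in[0,\infty].
\]

\begin{Thm}\label{main}
Let $G$ be a locally compact group, $1<p<\infty$, $\frac1p+\frac1{p'}=1$ and
$q=\max(p,p')$.

{\rm(a)} $A_p(G)$ is weakly amenable if and only if $q>\kappa(G)$.

{\rm(b)} Let $G$ be a Lie group and $X_1,\dots,X_d$ a basis of $\fg_q$. Every
derivation on $A_p(G)$ is given on test functions by
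\[
\Psi(u,v)=\sum_{i=1}^d T_i(v\,X_iu)
\]
with distributions $T_i$. Conversely, any smooth compactly supported
$T_1,\dots,T_d$ define a derivation on $A_p(G)$.
\end{Thm}

\begin{Cor}
{\rm(a)} $A(G)$ is weakly amenable iff the identity component $G^0$ is abelian,
and then $A_p(G)$ is weakly amenable for all $p$.

{\rm(b)} If $G$ is a Lie group of dimension at most $3$, for instance $\SU(2)$
or the $ax+b$ group, then $A_p(G)$ is weakly amenable for every $p\ne2$.

{\rm(c)} For $G=\SU(n)$ or $\mathit{SL}(n,\R)$, $A_p(G)$ is weakly amenable iff
$q>2n-2$. For the Heisenberg group $\He_n$ of dimension $2n+1$ the condition is
$q>2n$. For $G=\prod_n\SU(n)$ no $A_p(G)$ is weakly amenable.
\end{Cor}

Theorem \ref{main}(b) also leads to a classification of the cyclically amenable
Fourier algebras.

\begin{Thm}\label{cyc}
Let $G$ be a locally compact group and $\Gamma$ the closure of the commutator
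subgroup of $G^0$. Then $A(G)$ is cyclically amenable iff either $\Gamma$ is
trivial, or $\Gamma\cong\R$ and $\Gamma$ is central in $G^0$.
\end{Thm}

This settles the cases left open in \cite[Sec.\,6, Rem.\,(a)]{Lo}. The algebra
$A(\He_1)$ is cyclically amenable, although it is not weakly amenable. The
Fourier algebras of the motion groups $\widetilde{M(2)}$, $M(2)_{\cK}$ and of
the Gr\'elaud groups are not cyclically amenable.

\medskip\noindent{\bf Some History}\\
The first Fourier algebra known to carry a non-zero derivation was that of
$\mathit{SO}(3)$ (Johnson \cite{J}). Compact groups were then treated in
\cite{Pl,FSS}, the $ax+b$ and Heisenberg groups in \cite{CG1,CG2}, Lie groups in
\cite{LLSS} and all locally compact groups in \cite{Lo}. For abelian $G^0$, weak
amenability is due to Forrest and Runde \cite{FR} when $p=2$; for general $p$
see Samei \cite{Sa}. So part (a) of the Corollary is known, but our proof of it
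is independent of these papers. We know of no earlier result which decides the
question for some $p\ne2$ and some group with non-abelian $G^0$.

\begin{proof}[Proof of the Corollary]
By Proposition \ref{split}, $\kappa(G)=0$ if $G^0$ is abelian and
$\kappa(G)\ge2$ otherwise. This gives (a). The rest uses Proposition
\ref{kappa}, which shows first that $\kappa(G)=\kappa(\fg)$ for Lie groups. In
dimension at most $3$, coadjoint orbits have dimension at most $2$, so
$\kappa\le2$. The centralizer of a non-scalar $n\times n$ matrix has codimension
at least $2n-2$, with equality for the non-zero multiples of
$\operatorname{diag}(n-1,-1,\dots,-1)$. Hence $\kappa=2n-2$ for $\SU(n)$ and
$\mathit{SL}(n,\R)$, and $\kappa=\infty$ for the product. For $\He_n$ we have
$P(\omega)=(1+\omega(Z)^2)^n$, where $Z$ spans the centre.
\end{proof}

\begin{proof}[Outline of Proof of Theorem \ref{main}]
The form $\int(Xu)v$ is locally bounded as soon as the functions of the algebra
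have half a derivative in $L^2$ in the direction $X$. The exponent $\frac12$ is
familiar from Lipschitz algebras \cite{BCD}, and in \cite{J,CG1} the necessary
gain comes from orthogonality relations. We replace these by a local estimate
which is valid on every Lie group and needs no knowledge of the unitary dual.

In Section \ref{norms} we attach to each $\omega\in\fg^*$ an ellipsoid in $\fg$
of volume about $P(\omega)^{-1/2}$. It behaves like a subalgebra on which
$\omega$ is a character. In Section \ref{coeff} we decompose vectors into pieces
whose frequencies lie in the dual ellipsoids, and estimate their coefficients.
Interpolation then produces the derivations, while test functions built on the
same ellipsoids exclude all other directions (Section \ref{lie}). Section
\ref{general} removes the assumption that $G$ is a Lie group.

Vectors localized at a point of $\fg^*$ and the operators $\Op$ come from the
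quantitative orbit method of Nelson and Venkatesh \cite{NV}; cells adapted to
regular coadjoint orbits are used in \cite{N}. Lemmas \ref{temp} and \ref{part}
are modelled on H\"ormander's temperate metrics \cite[Ch.\,18]{Ho}, and Lemma
\ref{herz} uses a device of Herz \cite{He}. The forms of these ideas that we
need are proved below.
\end{proof}

\noindent{\bf Notations}\\
Integrals and $L^p$-spaces refer to a \emph{right} Haar measure, and
$\rho(x)\xi(y)=\xi(yx)$. Put
\[
u_{\xi,\eta}(x)=\int_G\xi(yx)\eta(y)\,dy .
\]
$A_p(G)$ consists of the sums $u=\sum u_{\xi_j,\eta_j}$ with
$\sum\|\xi_j\|_p\|\eta_j\|_{p'}<\infty$, and $\|u\|_{A_p}$ is the infimum of
these numbers. It is a regular Banach algebra of functions on $G$, in which the
compactly supported elements are dense \cite{He}. Translations and complex
conjugation are isometries. Inversion in $G$ exchanges $u_{\xi,\eta}$ and
$u_{\eta,\xi}$, hence $A_p(G)$ and $A_{p'}(G)$.

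For a Lie group, $\fg$ acts by left invariant vector fields, which are
skew-symmetric for the inner product $(\,|\,)$ of $L^2(G)$. The space $\cD(G)$
of test functions is densely and continuously included in $A_p(G)$. (A local
parametrix for a high power of an invariant Laplacian $\Delta$ gives
$u=\Delta^mu*f_1+u*f_0$ with fixed $f_0,f_1\in C_c(G)$.)

The constants in $\lesssim$, $\asymp$, $O(\cdot)$ may depend on the group, on
exponents and on fixed auxiliary functions and compact sets. They never depend
on the points of $\fg^*$ involved. We fix a smooth
$\theta:[0,\infty[\,\to[0,1]$ with $\theta=1$ on $[0,1]$ and $\theta=0$ on
$[2,\infty[$.

\section{The index $\kappa$}\label{index}

Choose an inner product on $\fg$ with $|[X,Y]|\le|X||Y|$ and use it to identify
$\fg^*$ with $\fg$. Let $n=\dim\fg$. Define commuting operators $B_\omega$
(skew-symmetric) and $S_\omega\ge1$ by
\[
\langle B_\omega X,Y\rangle=\omega([X,Y]),\qquad S_\omega=(1-B_\omega^2)^{1/2}.
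\]
Thus $|S_\omega X|^2=|X|^2+|B_\omega X|^2$, and $\rank B_\omega$ is the
dimension of the coadjoint orbit of $\omega$. If $s_1\ge\dots\ge s_n$ are the
singular values of $B_\omega$, then for an orthonormal basis
\begin{equation}\label{det}
P(\omega)=\prod_{i=1}^n(1+s_i^2)^{1/2}=\det S_\omega .
\end{equation}

\begin{Pro}\label{kappa}
{\rm(a)} $\fg_r$ is an ideal which does not depend on the basis. The maximum
$\kappa(\fg)$ exists and is rational.

{\rm(b)} If $\rank B_\omega<r$, then $\omega$ vanishes on $\fg_r$. For
$0<r\le2$ we have $\fg_r=[\fg,\fg]$.

{\rm(c)} $\kappa(\fh)\le\kappa(\fg)$ for subalgebras $\fh\subseteq\fg$, and
$\kappa(\fg\oplus\fg')=\max(\kappa(\fg),\kappa(\fg'))$.

{\rm(d)} For simple $\fg$, $\kappa(\fg)$ is the least dimension of a non-zero
coadjoint orbit.
\end{Pro}

\begin{proof}
(a) A change of basis replaces $B_\omega$ by $T^tB_\omega T$. This alters each
singular value, and hence $P$, by a bounded factor. So the subspace $\fg_r$ is
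independent of the basis. It is therefore invariant under automorphisms, and
thus an ideal. For $X\ne0$ the even function
$t\mapsto\inf\{P(\omega):\omega(X)=t\}\ge1$ is semialgebraic. Hence it is
asymptotic to $c\,t^{r(X)}$ for $t\to\infty$, with $c>0$ and rational
$r(X)\ge0$ (\cite[Vol.\,II, App.\,A.2]{Ho}). So $X\in\fg_r$ iff $r\le r(X)$.
Since the subspaces $\fg_r$ decrease, $r(X)$ takes at most $n$ values.

(b) The polynomial $t\mapsto P(t\omega)$ has degree $\rank B_\omega$. This gives
the first assertion, and with it $\fg_r\subseteq[\fg,\fg]$ for $r>0$. For
$r\le2$ the other inclusion follows from $P(\omega)\ge1+\|B_\omega\|^2$.

(c) $P(\omega)$ is the sum of all principal minors of the skew-symmetric matrix
$(\omega([X_i,X_j]))$, and these are non-negative. Extending a basis of $\fh$ we
get $P_{\fh}(\omega|_{\fh})\le P(\omega)$, so $\fh_r\subseteq\fg_r$. For a
direct sum, $P$ is the product of the two polynomials. Functionals vanishing on
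one summand then show that $(\fg\oplus\fg')_r=\fg_r\oplus\fg'_r$.

(d) Let $d$ be that dimension. Then $s_d$ is continuous and positive on the unit
sphere of $\fg^*$. Hence $P(\omega)\gtrsim|\omega|^d$ and $\fg_d=\fg$. For $r>d$
the ideal $\fg_r$ is proper by (b), hence zero.
\end{proof}

\begin{Ex}
In general $\kappa$ is not the dimension of an orbit. Let $\fg$ have a basis
$U_i,V_i$ $(i=1,2,3)$, $Z_1,\dots,Z_5$, where only the brackets
$[U_i,V_j]\in\operatorname{span}(Z_k)$ are non-zero. If $\omega$ takes the
values $x,y,z,s,t$ on $Z_1,\dots,Z_5$, these brackets are specified by
\[
\bigl(\omega([U_i,V_j])\bigr)=M=
\begin{pmatrix}x&s+t&s+3t\\ s-t&y&s+2t\\ s-3t&s-2t&z\end{pmatrix}.
\]
Then $P=\prod(1+\sigma_i^2)$, where $\sigma_1\ge\sigma_2\ge\sigma_3$ are the
singular values of $M$. The cubic $F=m_{21}m_{32}m_{13}-m_{12}m_{23}m_{31}$
vanishes on matrices of rank one, and $F(M)=12t^3$. So
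$|t|^3\lesssim\sigma_1^2\sigma_2\le P$, that is, $Z_5\in\fg_3$. By (b),
$\fg_r\subseteq\R Z_5$ for $r>2$. Now let $s=t^{3/2}\to\infty$. Changing
$m_{13}$ by $O(1)$ makes $F$ vanish, and suitable $x,y,z=O(s)$ then give a
matrix of rank one. For these $\omega$ we have $P\lesssim t^3$. Hence
$\kappa(\fg)=3$, and weak amenability fails exactly for $\frac32\le p\le3$.
\end{Ex}

\section{Norms attached to the coadjoint action}\label{norms}

In Sections \ref{norms}--\ref{lie}, $G$ is a Lie group. For $\omega\in\fg^*$
consider the mutually dual norms
\[
\|X\|_\omega=|S_\omega^{1/2}X|\ \text{ on }\fg,\qquad
\|\nu\|_\omega^*=|S_\omega^{-1/2}\nu|\ \text{ on }\fg^*.
\]
By \eqref{det}, the volume of the unit ball of $\|\cdot\|_\omega$ is a constant
times $P(\omega)^{-1/2}$.

\begin{Lem}\label{alg}
There is $r_0\in\,]0,1]$ such that the following holds for all $\omega$.

{\rm(a)} $|X|^2\le\|X\|_\omega^2\le|X|\,(|X|+|B_\omega X|)$ and
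$|\omega([X,Y])|\le\|X\|_\omega\|Y\|_\omega$.

{\rm(b)} $\|[X,Y]\|_\omega\lesssim\|X\|_\omega|Y|+|X|\,\|Y\|_\omega$.

{\rm(c)} If $f$ is holomorphic on the unit disc and $|X|\le r_0$, then
\[
\|f(\ad X)Y\|_\omega\lesssim\|Y\|_\omega+\|X\|_\omega|Y| .
\]
The same bound holds for the derivatives of any fixed order of
$X\mapsto f(\ad X)Y$ in directions of $\|\cdot\|_\omega$-norm at most $1$.
\end{Lem}

\begin{proof}
(a) follows from $S_\omega\ge1$, the Cauchy--Schwarz inequality and
$\|B_\omega S_\omega^{-1}\|\le1$.

(b) The Jacobi identity gives
$|B_\omega[X,Y]|\le|B_\omega X||Y|+|X||B_\omega Y|$. If $X,Y$ are unit
eigenvectors of $S_\omega$ with eigenvalues $\sigma,\sigma'$, then (a) yields
$\|[X,Y]\|_\omega^2\le1+\sigma+\sigma'\le2(\|X\|_\omega^2+\|Y\|_\omega^2)$.
The general case follows by expanding in an orthonormal eigenbasis.

(c) By (b), the norms $|Y|_\Lambda=|Y|+\Lambda^{-1}\|Y\|_\omega$ satisfy
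$|[X,Y]|_\Lambda\le C_0|X|_\Lambda|Y|_\Lambda$, with $C_0\ge1$ independent of
$\omega$ and $\Lambda>0$. Take $r_0\le1/(4C_0)$ and, for the given $X$, put
$\Lambda=(1+\|X\|_\omega)/r_0$. Then $\ad X$ has norm at most $\frac12$ for
$|\cdot|_\Lambda$, and the directions in question have norm at most $2$. So the
power series of $f(\ad X)Y$ and its derivatives are $O(|Y|_\Lambda)$ in this
norm. Now multiply by $\Lambda$.
\end{proof}

We take $r_0$ so small that $\exp$ is a diffeomorphism near $\{|X|\le r_0\}$.
In these coordinates the left and right invariant vector fields defined by $Y$
are
\[
Y^{+}(X)=\frac{\ad X}{1-e^{-\ad X}}\,Y,\qquad
Y^{-}(X)=\frac{\ad X}{e^{\ad X}-1}\,Y .
\]
We can write $Y^\pm(X)-Y=[X,f_\pm(\ad X)Y]$ with $f_\pm$ holomorphic on the unit
disc. Hence, for $\|Y\|_\omega\le1$ and $|X|\le r_0$,
\begin{equation}\label{field}
\|Y^\pm(X)\|_\omega+|\omega(Y^\pm(X)-Y)|\lesssim(1+\|X\|_\omega)^2,
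\end{equation}
and likewise for the derivatives of $Y^\pm$ and $\omega(Y^\pm-Y)$ considered in
(c).

For an ideal $\fa$ let $\lambda_\fa(\omega)$ be $1$ plus the euclidean norm of
$\omega|_\fa$. From (a) we get
\begin{equation}\label{ideal}
\|X\|_\omega\le\lambda_\fa(\omega)^{1/2}|X|\qquad(X\in\fa).
\end{equation}

\begin{Lem}\label{temp}
Let $R=1+\|\nu-\omega\|_\omega^*$. Then
$R^{-n-1}\|X\|_\omega\lesssim\|X\|_\nu\lesssim R^{n+1}\|X\|_\omega$.
\end{Lem}

\begin{proof}
For positive definite $S,S'$ and any $T$, the three lines theorem gives Heinz's
inequality $\|S'^{1/2}TS^{-1/2}\|^2\le\|T\|\,\|S'TS^{-1}\|$. We apply it twice.
Since $|S_\nu X|\le(1+|\nu-\nu'|)|S_{\nu'}X|$, we have
\begin{equation}\label{shift}
\|X\|_\nu\le(1+|\nu-\nu'|)^{1/2}\|X\|_{\nu'}\qquad(\nu,\nu'\in\fg^*).
\end{equation}
If $T$ is an automorphism of $\fg$ with $\|T^{\pm1}\|\le C$, then
$B_{\omega\circ T}=T^tB_\omega T$, so
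$|S_{\omega\circ T}X|\le C|S_\omega TX|$. Hence, also by symmetry,
\begin{equation}\label{auto}
C^{-1}\|TX\|_\omega\le\|X\|_{\omega\circ T}\le C\|TX\|_\omega .
\end{equation}

It remains to move $\omega$ close to $\nu$ by an automorphism. Write
$B=B_\omega$, $S=S_\omega$, and let $\sigma_1<\dots<\sigma_m$ be the eigenvalues
of $S$ exceeding $(2R/r_0)^2$. The component of $\nu-\omega$ in the remaining
eigenspaces has length $O(R^2)$. On the eigenspace of $\sigma_j$ we have
$|BY|\ge\sigma_j|Y|/2$. So there are $Y_j$ in these eigenspaces with
\[
\nu=\omega+\sum_jBY_j+O(R^2),\qquad\|Y_j\|_\omega\le2R,
\]
where errors are measured in $|\cdot|$. In particular
$|Y_j|\le2R\sigma_j^{-1/2}\le r_0$ and $|BY_j|\le2R\sigma_j^{1/2}$. Thus
$|BY_i||Y_j|\le4R^2$ for $i\le j$. Put $T_j=e^{\ad Y_j}$. Since
$\omega\circ\ad Y_j=BY_j$, we get
\[
\omega\circ T_j=\omega+BY_j+O(R^2),\qquad
(BY_i)\circ T_j=BY_i+O(R^2)\quad(i<j).
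\]
By induction, $T=T_1\cdots T_m$ satisfies $|\nu-\omega\circ T|\lesssim R^2$.
Moreover $\|T^{\pm1}\|\le e^n$, and by Lemma \ref{alg}(c) each $T_j^{\pm1}$ has
norm $O(R)$ for $\|\cdot\|_\omega$. Now use \eqref{shift} in both directions and
\eqref{auto}.
\end{proof}

When a sequence $(\omega_k)$ is given, a subscript $\omega_k$ is shortened to
$k$, and
\[
d_{kl}=\sup\{|(\omega_k-\omega_l)(X)|:\ \|X\|_k\le1,\ \|X\|_l\le1\}.
\]

\begin{Lem}\label{part}
There are a sequence $(\omega_k)$ in $\fg^*$, an integer $N>n$ and functions
$a_k\ge0$ on $\fg^*$ with $\sum a_k=1$, such that
$\sup_k\sum_l(1+d_{kl})^{-N}<\infty$ and the functions
$\nu\mapsto a_k(\omega_k+S_k^{1/2}\nu)$ form a bounded set in Schwartz space.
\end{Lem}

\begin{proof}
Put $E(\omega,R)=\{\nu:\|\nu-\omega\|^*_\omega\le R\}$ and $M=2n+2$. Choose a
maximal family for which the sets $E(\omega_k,1)$ are disjoint. If $E(\omega,R)$
meets $E(\omega',R)$, where $R\ge1$, then Lemma \ref{temp} at a common point
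shows that the norms at $\omega$ and $\omega'$ agree within a factor $CR^M$. By
maximality, the sets $E(\omega_k,R_0)$ therefore cover $\fg^*$ for some $R_0$.

If $E(\omega_l,R)$ meets $E(\omega_k,R)$, then $E(\omega_l,1)$ lies in
$E(\omega_k,CR^{M+1})$ and has at least $cR^{-Mn}$ times the volume of
$E(\omega_k,1)$. For given $k$ this can happen for only $O(R^{(2M+1)n})$ indices
$l$. By the bipolar theorem it does happen whenever $d_{kl}\le R$. Hence
$N=(2M+1)n+1$ is suitable.

Finally put $\tilde a_k(\nu)=\theta(\|\nu-\omega_k\|_k^*/R_0)$ and
$a_k=\tilde a_k/\sum_l\tilde a_l$. The denominator is at least $1$. On
$\supp\tilde a_k$ it has a bounded number of non-zero terms, and their norms are
uniformly equivalent to the norm at $\omega_k$. This gives the bounds for $a_k$.
\end{proof}

\section{Smoothness of coefficient functions}\label{coeff}

Keep $\omega_k,a_k,N$ as in Lemma \ref{part}. Let $D_\omega(X)=X-i\omega(X)$, a
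skew-symmetric operator on $\cD(G)$. For $\xi\in\cD(G)$ put
\[
\|\xi\|_{\omega,m}^2=\sum\|D_\omega(Y_1)\cdots D_\omega(Y_j)\xi\|_2^2,
\]
where $0\le j\le m$ and each $Y_i$ runs through an orthonormal basis for
$\|\cdot\|_\omega$.

\begin{Lem}\label{orth}
For finitely many $\xi_k\in\cD(G)$ we have
$\|\sum\xi_k\|_2^2\lesssim\sum\|\xi_k\|_{k,N}^2$.
\end{Lem}

\begin{proof}
Choose $X$ with $\|X\|_k,\|X\|_l\le1$ and $D_k(X)-D_l(X)=id_{kl}$. Then
\[
(id_{kl})^N(\xi_k|\xi_l)=\sum_{j=0}^N\binom Nj
\bigl(D_k(X)^j\xi_k\,\big|\,D_l(X)^{N-j}\xi_l\bigr).
\]
So $|(\xi_k|\xi_l)|\lesssim(1+d_{kl})^{-N}\|\xi_k\|_{k,N}\|\xi_l\|_{l,N}$, and
Schur's test applies.
\end{proof}

The next lemma is our substitute for the orthogonality relations.

\begin{Lem}\label{decay}
For compact $K\subseteq G$, $\xi\in\cD(G)$, $\eta\in L^2(G)$ and
$\omega\in\fg^*$,
\[
\int_K|u_{\xi,\eta}(x)|^2dx\lesssim
P(\omega)^{-1/2}\,\|\xi\|_{\omega,N}^2\,\|\eta\|_2^2 .
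\]
\end{Lem}

\begin{proof}
Let $x=\exp X$ with $|X|\le r_0$. Put $W=B_\omega S_\omega^{-1}X$, $Y=W^+(X)$
and $Y'=W^-(X)$. Then $Y'=\Ad(x^{-1})Y$ and $Y-Y'=[X,W]$. Since $|W|\le1$ and
$\|W\|_\omega\le\|X\|_\omega$, Lemma \ref{alg}(c) gives
$\|Y\|_\omega,\|Y'\|_\omega\lesssim\|X\|_\omega$. On the other hand,
\[
t:=\omega(Y-Y')=\langle(S_\omega-S_\omega^{-1})X,X\rangle\ge\|X\|_\omega^2-1 .
\]
Iterating the relation $it\rho(x)=\rho(x)D_\omega(Y')-D_\omega(Y)\rho(x)$ we get
\[
(it)^N(\rho(x)\xi|\xi)=\sum_{j=0}^N\binom Nj
\bigl(\rho(x)D_\omega(Y')^j\xi\,\big|\,D_\omega(Y)^{N-j}\xi\bigr).
\]
Together with the trivial bound for $\|X\|_\omega\le2$ this shows
\[
|(\rho(\exp X)\xi|\xi)|\lesssim(1+\|X\|_\omega)^{-N}\|\xi\|_{\omega,N}^2 .
\]
As $N>n$, the right side has integral
$O(P(\omega)^{-1/2}\|\xi\|_{\omega,N}^2)$ over $\fg$.

Let $U$ be a compact neighbourhood of $e$ with
$U^{-1}U\subseteq\exp\{|X|\le r_0\}$. Schur's test for the kernel
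$(\rho(y^{-1}x)\xi|\xi)$ on $U\times U$ gives
\[
\Bigl\|\int_Uh(x)\rho(x)\xi\,dx\Bigr\|_2^2\lesssim
P(\omega)^{-1/2}\|\xi\|_{\omega,N}^2\|h\|_2^2 .
\]
By duality this is the assertion for $K=U$. Since
$u_{\xi,\eta}(ax)=u_{\xi,\rho(a^{-1})\eta}(x)$, it follows for finite unions of
sets $aU$.
\end{proof}

Fix $\chi\in\cD(\fg)$ with $\chi(0)=1$ and support in $\{|X|<r_0\}$. A sequence
of functions $b_k$ on $\fg$, supported in $\supp\chi$, is called
\emph{admissible} if the functions $P(\omega_k)^{-1/2}\,b_k\circ S_k^{-1/2}$
form a bounded set in Schwartz space. Put
\[
\Op_k(b)=\int_\fg e^{-i\omega_k(X)}b(X)\rho(\exp X)\,dX .
\]
These operators preserve $\cD(G)$. For an admissible sequence the $\Op_k(b_k)$
are uniformly bounded on $L^2(G)$, since $\|b_k\|_1\lesssim1$. Their adjoints
come from the admissible sequence $\overline{b_k(-X)}$.

\begin{Lem}\label{op}
{\rm(a)} If $(b_k)$ is admissible and $\|Y_k\|_k\le1$, then the operators
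$\Op_k(b_k)D_k(Y_k)$ and $D_k(Y_k)\Op_k(b_k)$ again come from admissible
sequences.

{\rm(b)} If $(b_k)$ is admissible, then
$\sum_k\|\Op_k(b_k)\xi\|_{k,2N}^2\lesssim\|\xi\|_2^2$ for $\xi\in\cD(G)$.

{\rm(c)} There is an admissible sequence with $\sum_k\Op_k(b_k)\xi=\xi$, weakly
in $L^2(G)$, for all $\xi\in\cD(G)$.
\end{Lem}

\begin{proof}
(a) The operators $\rho(\exp X)Y$ and $Y\rho(\exp X)$ are the derivatives of
$\rho(\exp X)$ along $Y^+$ and $Y^-$. Integration by parts shows that the two
products are $\Op_k(b_k^\pm)$, where
\[
b_k^\pm=i\,\omega_k(Y_k^\pm-Y_k)\,b_k-\operatorname{div}(b_kY_k^\pm).
\]
These sequences are admissible by \eqref{field} and its version for derivatives.

(b) Write $A_k=\Op_k(b_k)$. For finitely many $\xi_k\in\cD(G)$, Lemma
\ref{orth} and (a) give
\[
\Bigl\|\sum A_k^*\xi_k\Bigr\|_2^2\lesssim\sum\|A_k^*\xi_k\|_{k,N}^2
\lesssim\sum\|\xi_k\|_2^2 .
\]
By duality, $\sum\|A_k\xi\|_2^2\lesssim\|\xi\|_2^2$. Using (a) again, we can
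apply this to each of the finitely many terms defining $\|\cdot\|_{k,2N}$.

(c) Take $b_k(X)=\chi(X)(2\pi)^{-n}\int a_k(\omega_k+\nu)e^{-i\nu(X)}d\nu$. This
is admissible by Lemma \ref{part} and because $\|S_k^{-1/2}\|\le1$. For
$\eta\in L^2(G)$ the function $F(X)=\chi(X)(\rho(\exp X)\xi|\eta)$ belongs to
$\cD(\fg)$, and $(\Op_k(b_k)\xi|\eta)=(2\pi)^{-n}\int a_k\widehat F$. The sum
over $k$ is $F(0)=(\xi|\eta)$.
\end{proof}

\begin{Pro}\label{smooth}
Let $q\ge2$, $X\in\fg_q$, $\phi\in\cD(G)$, and let $m\ge q/4$ be an integer. For
$\zeta\in\cD(G)$, $\xi=X^m\zeta$, $\eta\in L^2(G)$ and all $\tau\ge1$,
\[
\|\phi\,u_{\xi,\eta}\|_2\lesssim
\tau^{-q/4}\bigl(\|\xi\|_2+\tau^m\|\zeta\|_2\bigr)\|\eta\|_2 .
\]
\end{Pro}

\begin{proof}
Assume $|X|\le1$ and $\|\eta\|_2=1$. Put $\lambda_k=\lambda_{\fg_q}(\omega_k)$,
so that $\lambda_k^q\lesssim P(\omega_k)$. With $(b_k)$ from Lemma \ref{op}(c)
let $\xi_k=\Op_k(b_k)\xi$. Then $u_{\xi,\eta}=\sum u_{\xi_k,\eta}$ pointwise. We
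have
\[
D_k(Y)(\phi\,u_{\xi_k,\eta})=(Y\phi)\,u_{\xi_k,\eta}+\phi\,u_{D_k(Y)\xi_k,\eta}
\]
and $|Y|\le\|Y\|_k$. So Fatou's lemma and Lemmas \ref{orth} and \ref{decay} give
\[
\|\phi\,u_{\xi,\eta}\|_2^2\lesssim\sum_k\|\phi\,u_{\xi_k,\eta}\|_{k,N}^2
\lesssim\sum_k\lambda_k^{-q/2}\|\xi_k\|_{k,2N}^2 .
\]
By Lemma \ref{op}(b), the terms with $\lambda_k\ge\tau$ contribute
$O(\tau^{-q/2}\|\xi\|_2^2)$. For the others write $X=D_k(X)+i\omega_k(X)$. Here
$|\omega_k(X)|\le\lambda_k$, and $\|X\|_k\le\lambda_k$ by \eqref{ideal}. Hence
Lemma \ref{op}(a) gives $\xi_k=\lambda_k^m\Op_k(b_k')\zeta$ with $(b'_k)$
admissible. As $2m\ge q/2$, the terms with $\lambda_k<\tau$ contribute
$O(\tau^{2m-q/2}\|\zeta\|_2^2)$.
\end{proof}

\section{Lie groups}\label{lie}

We prove Theorem \ref{main}(b). Inversion carries the vector fields with values
in an ideal to fields of the same kind, and it changes Haar measure by a smooth
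factor. So we may assume $p\le2$, that is, $q=p'$. For a compactly supported
smooth complex vector field $V$ put
\[
\Psi_V(u,v)=\int_G(Vu)\,v\,dx\qquad(u,v\in\cD(G)).
\]
This form satisfies the Leibniz rule. Let $\cV$ be the space of those $V$ for
which it is bounded in the norm of $A_p(G)$, and hence extends to a derivation.

\begin{Pro}\label{exist}
$\psi X\in\cV$ for all $X\in\fg_q$ and $\psi\in\cD(G)$.
\end{Pro}

\begin{proof}
Write $\rho(\exp tX)=e^{itA}$ on $L^2(G)$, with $A$ self-adjoint. We claim that
for compact $K\subseteq G$,
\begin{equation}\label{half}
\bigl\||A|^{1/2}u\bigr\|_2\lesssim\|u\|_{A_p}\qquad
(u\in\cD(G),\ \supp u\subseteq K).
\end{equation}
This suffices: if $\psi_1\in\cD(G)$ equals $1$ on $\supp\psi$, then
\[
\Psi_{\psi X}(u,v)=\int X(\psi u)\,\psi_1v\,dx-\int(X\psi)\,uv\,dx .
\]
The first integral is controlled by \eqref{half} and the second by uniform
norms.

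Take an integer $m\ge q/4$ and a non-zero smooth $\ell\ge0$ supported in
$[-\frac12,\frac12]$. For $j\ge0$ put
\[
Q_j=\int\ell^{(m)}(t)\,\rho(\exp2^{-j}tX)\,dt=\gamma(2^{-j}A),\qquad
\gamma(s)=(-is)^m\!\int\ell(t)e^{ist}dt .
\]
The Schwartz function $\gamma$ vanishes at $0$ and has no zero with
$1\le|s|\le2$. By the spectral theorem,
\begin{equation}\label{lp}
\bigl\||A|^{1/2}u\bigr\|_2^2\lesssim
\|u\|_2^2+\sum_{j\ge0}2^j\|\phi\,Q_j^2u\|_2^2,
\end{equation}
where $\phi\in\cD(G)$ equals $1$ on $K\exp([-1,1]X)$.

Consider the bilinear map $(\xi,\eta)\mapsto\phi\,u_{Q_j\xi,\eta}$. For
$\xi\in\cD(G)$, integration by parts gives $Q_j\xi=X^m\zeta$ with
$\zeta\in\cD(G)$ and $\|\zeta\|_2\lesssim2^{-jm}\|\xi\|_2$. By Proposition
\ref{smooth} with $\tau=2^j$, the map has norm $O(2^{-jq/4})$ from
$L^2\times L^2$ to $L^2$. It clearly has norm $O(1)$ from $L^1\times L^\infty$
to $L^\infty$. The bilinear Riesz--Thorin theorem, with weight $2/q$ on the
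first estimate, gives the norm $O(2^{-j/2})$ from $L^p\times L^q$ to $L^q$.
Since $q\ge2$, $\phi$ has compact support and
$Q_ju_{\xi,\eta}=u_{Q_j\xi,\eta}$, we obtain
\begin{equation}\label{int}
2^{j/2}\|\phi\,Q_j^2u_{\xi,\eta}\|_2\lesssim\|Q_j\xi\|_p\|\eta\|_q .
\end{equation}

By Mikhlin's theorem the finite sums $\sum\pm\gamma(2^{-j}s)$ are uniformly
bounded multipliers of $L^p(\R)$. The transference theorem \cite{CW} says that
for compactly supported $h\in L^1(\R)$, the norm of $\int h(t)\rho(\exp tX)dt$
on $L^p(G)$ is at most that of convolution by $h$ on $L^p(\R)$. So the finite
sums $\sum\pm Q_j$ are uniformly bounded on $L^p(G)$. As $L^p$ has cotype $2$
for $p\le2$, averaging over the signs gives
$\sum_j\|Q_j\xi\|_p^2\lesssim\|\xi\|_p^2$. With \eqref{int} and the triangle
inequality we conclude that
$(\sum_j2^j\|\phi\,Q_j^2u\|_2^2)^{1/2}\lesssim\|u\|_{A_p}$ for all
$u\in A_p(G)$. Now \eqref{lp} implies \eqref{half}.
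\end{proof}

For the converse, note first that on any locally compact group a derivation on
$A_p(G)$ is \emph{local}: $\Psi(u,v)=0$ when $u,v$ have disjoint compact
supports. Indeed, choose $w\in A_p(G)$ with $wu=u$ and $wv=0$. Then
$\Psi(u,v)=\Psi(u,wv)+\Psi(w,uv)=0$.

\begin{Lem}\label{struct}
There is an ideal $\fa$ of $\fg$ such that $\psi X\in\cV$ for all $X\in\fa$,
$\psi\in\cD(G)$, and such that every derivation on $A_p(G)$ has the form
$\sum T_i(v\,X_iu)$ with $X_i\in\fa$ and distributions $T_i$.
\end{Lem}

\begin{proof}
Regard vector fields as $\fg_{\mathbb C}$-valued functions by left translation.
The space $\cV$ is a $C^\infty(G)$-module, invariant under complex conjugation,
left translations and inner automorphisms. Hence $\{V(e):V\in\cV\}$ is the
complexification of an ideal $\fa$, and all $V\in\cV$ take their values in
$\fa_{\mathbb C}$. Choose fields in $\cV$ whose values at $e$ form a basis of
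$\fa_{\mathbb C}$. Near $e$, each $X\in\fa$ is a combination of them with smooth
coefficients. Translations and a partition of unity give $\psi X\in\cV$ for all
$\psi$.

Let $\Psi$ be a derivation and $v\in\cD(G)$. By locality, $\Psi(u,v)$ makes
sense whenever $u$ is smooth near $\supp v$. If $\supp v$ lies in a chart with
coordinates $y_i$, then $\Psi(u,v)=\sum\Psi(y_i,v\,\partial_iu)$. This holds for
polynomials $u$ by the Leibniz rule, and then for all smooth $u$ by continuity.
Thus $\Psi(u,v)=\sum_{i=1}^nT_i(v\,X_iu)$ for a basis $(X_i)$ of $\fg$ and
distributions $T_i$. For $h\in\cD(G)$ the bounded form
$\int h(a)\Psi(u(a\,\cdot),v(a\,\cdot))\,da$ has the same shape, with the smooth
coefficients $y\mapsto T_i(x\mapsto h(yx^{-1}))$. After multiplication by any
test function these coefficients define a field in $\cV$, so they form an
$\fa_{\mathbb C}$-valued function. Letting $h\to\delta_e$ we see that
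$\sum T_iX_i$ is $\fa_{\mathbb C}$-valued.
\end{proof}

\begin{Pro}\label{nec}
The ideal $\fa$ is contained in $\fg_q$.
\end{Pro}

\begin{proof}
Let $\omega\in\fg^*$, $\mu=P(\omega)^{-1/2}$ and
$\Omega=\exp\{\|Y\|_\omega\le\varepsilon\}=\Omega^{-1}$. By Lemma \ref{alg} we
have $\|[Y,Y']\|_\omega\lesssim\|Y\|_\omega\|Y'\|_\omega$. The
Campbell--Hausdorff series therefore allows us to fix $\varepsilon\in\,]0,r_0]$,
independently of $\omega$, such that
$\Omega^4\subseteq\exp\{\|Y\|_\omega\le r_0\}$. Then $\Omega$, $\Omega^2$ and
$\Omega^4$ have measure $\asymp\mu$. Define $\xi\in\cD(G)$, supported in
$\Omega$, by
\[
\xi(\exp Y)=e^{i\omega(Y)}\,\theta(2\|Y\|_\omega/\varepsilon).
\]
Then $\|\xi\|_2^2\asymp\mu$ and $\|\xi\|_p\|\xi\|_q\lesssim\mu$. By
\eqref{field}, $|D_\omega(Y)\xi|\lesssim\|Y\|_\omega$ for all $Y\in\fg$. Hence
$u_0=\|\xi\|_2^{-2}u_{\xi,\bar\xi}$ satisfies
\[
\supp u_0\subseteq\Omega^2,\qquad|u_0|\le u_0(e)=1,\qquad
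|D_\omega(Y)u_0|\lesssim\|Y\|_\omega .
\]
Integrating the last bound along $\exp tY$ gives
$|e^{-i\omega(Y)}u_0(\exp Y)-1|\lesssim\|Y\|_\omega$. So
$\|u_0\|_2^2\gtrsim\mu$, and for $X\in\fg$
\begin{equation}\label{one}
\Bigl|\int(Xu_0)\,\bar u_0\,dx\Bigr|\ge
\bigl(c\,|\omega(X)|-C\|X\|_\omega\bigr)\mu .
\end{equation}

Fix a compact neighbourhood $U$ of $e$. Choose a maximal family
$x_1,\dots,x_J\in U$ for which the sets $x_j\Omega^2$ are disjoint. The sets
$x_j\Omega^4$ cover $U$, so $J\asymp\mu^{-1}$. Put
\[
u=\sum_ju_0(x_j^{-1}\,\cdot)=\|\xi\|_2^{-2}\,u_{\xi,\eta},\qquad
\eta=\sum_j\rho(x_j)\bar\xi .
\]
The summands of $\eta$ are supported in the disjoint sets $(x_j\Omega)^{-1}$.
Hence $\|\eta\|_q=J^{1/q}\|\xi\|_q$ and
\[
\|u\|_{A_p}^2\lesssim J^{2/q}\asymp P(\omega)^{1/q}.
\]
The summands of $u$ also have disjoint supports, contained in a compact set
which does not depend on $\omega$. Let $\psi\in\cD(G)$ equal $1$ on this set.
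Then $\Psi_{\psi X}(u,\bar u)$ is the integral in \eqref{one}, multiplied by a
sum of $J$ positive modular factors, each $\asymp1$. For $X$ in a basis of $\fa$
the forms $\Psi_{\psi X}$ are bounded, so
\[
|\omega(X)|\lesssim\|X\|_\omega+P(\omega)^{1/q}.
\]
By \eqref{ideal} this gives
$\lambda_\fa(\omega)\lesssim\lambda_\fa(\omega)^{1/2}+P(\omega)^{1/q}$. Since
$P\ge1$, it follows that $\lambda_\fa(\omega)^q\lesssim P(\omega)$.
\end{proof}

Propositions \ref{exist}, \ref{nec} and Lemma \ref{struct} prove Theorem
\ref{main}(b). In particular, for a Lie group, $A_p(G)$ is weakly amenable iff
$\fg_q=0$, that is, iff $q>\kappa(\fg)$.

\section{Locally compact groups}\label{general}

Now $G$ and $p$ are arbitrary. By the local splitting theorem of Iwasawa and
Glu\v{s}kov (\cite{Gl}, see also \cite{HK}) there are a connected Lie group $L$,
a compact group $K$ and an open continuous homomorphism
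\[
j:L\times K\to G
\]
with discrete kernel. The image of $L\times K^0$ is dense in $G^0$
(\cite[7.12]{HR}). Let $K_1$ range over the closed normal subgroups of $K$ for
which $K/K_1$ is a Lie group. They form a downward directed family with trivial
intersection. The Lie algebra of $K/K_1$ is a direct sum of an abelian algebra
and simple algebras. Let $\Sigma$ be the set of all simple algebras which occur.
The commutator subgroup of $K^0$ is the quotient of a product of compact simple
Lie groups by a totally disconnected central subgroup (\cite[Th.\,9.19]{HM}).
Hence each $\fs\in\Sigma$ is the Lie algebra of a group immersed in $K$, and so
in $G$.

\begin{Pro}\label{split}
We have
\[
\kappa(G)=\sup_{K_1}\kappa(L\times K/K_1)
=\sup\bigl(\{\kappa(\fl)\}\cup\{\kappa(\fs):\fs\in\Sigma\}\bigr).
\]
If $\kappa(G)$ is finite, it is attained by an immersed group. It is $0$ for
abelian $G^0$ and at least $2$ otherwise.
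\end{Pro}

\begin{proof}
The two suprema agree by Proposition \ref{kappa}(c), and they are at most
$\kappa(G)$ by the preceding remarks. An immersion $H\to G$, followed by a local
inverse of $j$, induces homomorphisms from $\fh$ to the Lie algebras of the
groups $L\times K/K_1$. Their kernels are directed downward and have
intersection zero, so one of them is zero. This gives the other inequality. The
numbers $\kappa(\fs)$ are integers, hence a finite supremum is attained. Finally,
$G^0$ is abelian iff $\fl$ is abelian and $\Sigma$ is empty; now use Proposition
\ref{kappa}(b).
\end{proof}

\begin{Lem}\label{herz}
Let $H,G$ be locally compact groups and $\iota$ a continuous local homomorphism
from $H$ to $G$. There is an open neighbourhood $W$ of $e$ in $H$ such that
$u\mapsto\phi\cdot(u\circ\iota)$ is bounded from $A_p(G)$ to $A_p(H)$ for every
$\phi\in A_p(H)$ with compact support in $W$.
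\end{Lem}

\begin{proof}
Choose $\alpha,\beta\in C_c(H)$, supported close to $e$, such that
$u_{\alpha,\beta}=1$ on a neighbourhood $W$ of $e$. For $\xi,\eta\in C_c(G)$ and
$z\in G$ put $\xi^z(y)=\alpha(y)\xi(z\iota(y))$ and
$\eta^z(y)=\beta(y)\eta(z\iota(y))$. Fubini's theorem and the right invariance
of $dz$ give
\[
u_{\alpha,\beta}\cdot(u_{\xi,\eta}\circ\iota)=\int_Gu_{\xi^z,\eta^z}\,dz,\qquad
\int_G\|\xi^z\|_p^p\,dz=\|\alpha\|_p^p\|\xi\|_p^p,
\]
and similarly for $\eta^z$. By H\"older's inequality, the function on the left
has norm at most $\|\alpha\|_p\|\beta\|_{p'}\|\xi\|_p\|\eta\|_{p'}$ in $A_p(H)$.
The bound extends by density and summation. Now multiply by $\phi$.
\end{proof}

Let $\phi,\psi\in A_p(H)$ have compact support in $W$, with $\phi=1$ near
$\supp\psi$. For a derivation $\Psi$ on $A_p(H)$ put
\[
\Psi^\iota(u,v)=\Psi\bigl(\phi\cdot(u\circ\iota),\,\psi\cdot(v\circ\iota)\bigr).
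\]
By locality we can replace $\phi$ by $\phi^2$ here. It follows that $\Psi^\iota$
is a derivation on $A_p(G)$.

\begin{Lem}\label{pull}
Let $\iota:H\to G$ be an immersion. Let $V\ne0$ be a smooth real vector field on
$H$ with values in $\fh_q$ and compact support in $W$, and take $\psi=1$ near
$\supp V$. Then $\Psi_V^\iota\ne0$, and it is cyclic if $\Psi_V$ is cyclic.
\end{Lem}

\begin{proof}
We take $W$ so small that $\iota$ is injective on it. Let $\mathcal U$ consist
of the $u\in A_p(G)$ for which $u\circ\iota$ is smooth. This space is invariant
under left translation by $\iota(H)$. It is dense, because it contains all
$\int h(y)u(\,\cdot\,\iota(y))\,dy$ with $h\in\cD(H)$, $u\in A_p(G)$. For
$u\in\mathcal U$ we have
\[
\Psi_V^\iota(u,v)=\int_HV(u\circ\iota)\,(v\circ\iota)\,dy ,
\]
which gives the assertion on cyclicity. The functions $v\circ\iota$ are
uniformly dense in $C(\supp V)$. So if $\Psi_V^\iota=0$, then
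$V(u\circ\iota)=0$ for all $u\in\mathcal U$. Let $X\ne0$ be a value of $V$. By
translation invariance, $X(u\circ\iota)=0$ everywhere. Thus
$u(\iota(\exp tX))=u(e)$ for all $u\in\mathcal U$ and $t\in\R$. This puts
$\exp\R X$ into the discrete kernel of $\iota$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
If $q\le\kappa(G)$, Proposition \ref{split} provides an immersed $H$ with
$\fh_q\ne0$. By Lemma \ref{pull}, $A_p(G)$ is not weakly amenable.

Let $q>\kappa(G)$. By Proposition \ref{split} and Section \ref{lie}, all the
algebras $A_p(L\times K/K_1)$ are weakly amenable. They map contractively into
$A_p(L\times K)$. Their images are directed upward and have dense union, since
the $K_1$-invariant functions together are dense in $L^p$ and in $L^{p'}$. So
$A_p(L\times K)$ is weakly amenable.

Suppose that $\Psi\ne0$ is a derivation on $A_p(G)$. Partitions of unity and
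locality show the following.
\begin{itemize}
\item[$(*)$] For every neighbourhood $U$ of $e$, some left translate of $\Psi$
is non-zero on a pair $u,v$ with compact supports in $U$.
\end{itemize}
Apply Lemma \ref{herz} to a local inverse $\iota$ of $j$, with $\psi=1$ near
$e$. Take $U$ small and replace $\Psi$ by the translate in $(*)$. By Lemma
\ref{herz} for $j$, the functions $u,v$ correspond under $\iota$ to elements
$u',v'$ of $A_p(L\times K)$ supported near $e$. Then
$\Psi^\iota(u',v')=\Psi(u,v)\ne0$, which is impossible.
\end{proof}

\section{Cyclic derivations}\label{cyclic}

Here $p=q=2$, so $\fh_q=[\fh,\fh]$ for every Lie algebra $\fh$. We use two known
facts.
\begin{itemize}
\item[(i)] The closure of an immersed $ax+b$ group is isomorphic to the $ax+b$
group. The closure of an immersed $\He_1$ is isomorphic to $\He_1$ or to one of
Losert's groups $\He_{\cK}$, in which the centre is replaced by a compact group
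$\cK$ (\cite[proof of Prop.\,1]{Lo}).
\item[(ii)] If $G$ has a closed subgroup isomorphic to the $ax+b$ group or to
some $\He_{\cK}$, then $A(G)$ is not cyclically amenable (\cite{CG1} and
\cite[Sec.\,6]{Lo}).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{cyc}]
\emph{Necessity.} Let $A(G)$ be cyclically amenable and let $H$ be immersed in
$G$. Suppose that $X,Y\in[\fh,\fh]$ are linearly independent. For real
$f\in\cD(H)$ with small support, $f(e)=0$ and $Yf(e)\ne0$, consider
\[
V=(Yf)X-(Xf)Y-f\,[X,Y].
\]
This field is non-zero and has values in $[\fh,\fh]$. Integration by parts gives
$\int Vu\,dx=0$ for all $u\in\cD(H)$, so $\Psi_V$ is cyclic. This contradicts
Lemma \ref{pull}. Thus $\dim[\fh,\fh]\le1$.

In the notation of Section \ref{general}, it follows that $K^0$ is abelian and
$\dim[\fl,\fl]\le1$. If $\fl$ is abelian, $\Gamma$ is trivial. Otherwise
$[\fl,\fl]=\R Z$, and $\Gamma$ is the closure of $j(\exp\R Z)$. If $Z$ were not
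central in $\fl$, the $ax+b$ group would be immersed in $G$, contrary to (i) and
(ii). So $Z$ is central, and $\Gamma$ is central in $G^0$. Writing $Z=[X,Y]$ we
obtain an immersion of $\He_1$. By (i) and (ii) the closure of its image is
isomorphic to $\He_1$. Its closed commutator subgroup is $\Gamma$, hence
$\Gamma\cong\R$.

\emph{Sufficiency.} If $\Gamma$ is trivial, $A(G)$ is weakly amenable. Let
$\Gamma\cong\R$ be central in $G^0$, and suppose that $\Psi\ne0$ is a cyclic
derivation. By $(*)$ we may pass to an open almost connected subgroup. This is a
projective limit of Lie quotients by compact normal subgroups. By density, as in
Section \ref{general}, we may pass to one such quotient, and by $(*)$ again to
its identity component $H$. Now $G^0$ maps onto $H$ with compact kernel. So
$\Gamma$ maps isomorphically onto a closed central subgroup $\exp\R Z\cong\R$ of
$H$, and $[\fh,\fh]\subseteq\R Z$.

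By Theorem \ref{main}(b), $\Psi(u,v)=T(v\,Zu)$ on $\cD(H)$. Cyclicity gives
$T(Zf)=0$ for all test functions $f$. Hence $\Psi(Zu,v)+\Psi(u,Zv)=0$, and so
$\Psi(R_su,R_sv)=\Psi(u,v)$ for $R_s=\rho(\exp sZ)$. Let $w(s)=\max(1-|s|,0)$
and
\[
W_{t,r}=\int w(s/r)\,e^{its}R_s\,ds\qquad(t\in\R,\ r>0).
\]
On $L^2(H)$ this operator is positive, because $\widehat w\ge0$, and it commutes
with $\rho(H)$. For $u=u_{\xi,\bar\eta}$ with $\xi,\eta\in\cD(H)$ we therefore
have
\[
\|W_{t,r}u\|_{A(H)}^2\le(W_{t,r}\xi|\xi)\,(W_{t,r}\eta|\eta).
\]
This is bounded in $r$, since $(R_s\xi|\xi)$ and $(R_s\eta|\eta)$ vanish for
large $|s|$. Let $v$ be another function of the same kind. Then
$F(s)=\Psi(R_su,v)$ is continuous and, by locality, compactly supported. By
invariance,
\[
r^{-1}\Psi(W_{t,r}u,W_{-t,r}v)=\int(w*w)(s/r)\,e^{its}F(s)\,ds .
\]
Letting $r\to\infty$ gives $\int e^{its}F(s)\,ds=0$ for all $t$. Thus
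$\Psi(u,v)=F(0)=0$. Such functions span a dense subspace of $A(H)$, so
$\Psi=0$, a contradiction.
\end{proof}

\end{document}
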